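# Near-tight query complexity of star-convex optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee and Valiant showed that any measurable star-convex function on $\mathbb R^n$ can be minimized to high accuracy with polynomially many evaluations. We determine the polynomial, up to one logarithmic factor. Let $B$ bound the function, and suppose we want a Gaussian with all but $\delta$ of its mass on $\varepsilon$-optimal points. For large $n$ and $B/\varepsilon\ge n^{C}$, this requires $\Omega(n^3\log^3(B/\varepsilon)/\delta)$ evaluations. We give an efficient algorithm that matches this bound up to a factor $O(\log n+\log\log(B/\varepsilon))$. In particular, star-convex optimization is polynomially harder than convex optimization. Both bounds extend to nonsmooth quasar-convex functions.

## 1. Introduction

### The problem

Let $\gamma\in(0,1]$. Call $f:\mathbb R^n\to\mathbb R$ *$\gamma$-star-convex* if it has a global minimizer $x^*$, with value $f^*$, such that
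$$f(x^*+t(x-x^*))-f^*\le t^\gamma\,(f(x)-f^*)\qquad(x\in\mathbb R^n,\ 0\le t\le1).$$
The case $\gamma=1$ is star-convexity. For differentiable $f$, the condition is equivalent to $\gamma$-quasar-convexity: $\nabla f(x)\cdot(x-x^*)\ge\gamma(f(x)-f^*)$.

We use the model of Lee and Valiant [LV]. A $\gamma$-star-convex function is *admissible* if it is Lebesgue measurable, $|x^*|\le R$, and $|f(x)|\le B$ for $|x|\le10nR$. The algorithm knows $R,B,\gamma$, but not $f^*$.

Throughout, Gaussians are nondegenerate. Given a Gaussian $G$, the *weak oracle* draws a hidden point from $G$ and returns its function value to a requested accuracy. The stronger *exact oracle* returns $f(x)$ at any chosen point. An *$(\varepsilon,\delta)$-solution* is a Gaussian $G$ with
$$G\{x:f(x)>f^*+\varepsilon\}\le\delta .$$
As in [LV], we do not track rounding in the algorithm's own arithmetic. Real operations, elementary functions and random scalars have unit cost.

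### Previous results

For $\gamma=1$, the main theorem of [LV] finds an $(\varepsilon,\delta)$-solution with failure probability $F$ in time $\operatorname{poly}(n,1/\delta,\log\frac1\varepsilon,\log\frac1F,\log R,\log B)$. The exponents are not stated or optimized there. Write $L=\log(2nB/\varepsilon)$. Their parameters allow at least order $n^2L/\delta$ iterations, and prescribe at least order $n^{6.5}L^3/\delta^3$ samples per gradient estimate. The resulting bound is therefore no better than
$$n^{8.5}L^4/\delta^4 .$$

I know of no later improvement for this class. The faster methods for star-convex and quasar-convex functions in [NP, HSS, GH] assume smoothness and, without further growth conditions, have polynomial dependence on $1/\varepsilon$.

On the lower-bound side, an example in [LV] shows that order $1/\delta$ queries are needed. For convex functions on a ball, Kerger [K] proved an $\Omega(n^2/\log n)$ bound for deterministic algorithms, and Zhang, Zhang, Qi and Lin [ZZQL] proved it for randomized ones. Convex instances cannot give much more, since Protasov's method [P] uses $O(n^2\log n\log(1/\varepsilon))$ exact evaluations for relative accuracy $\varepsilon$.

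### New results

**Theorem 1 (algorithm).** Let $n\ge2$, $0<\varepsilon\le B$, $0<\delta<1$, and $L=\gamma^{-1}\log\frac{2nB}{\gamma\varepsilon}$. There is an algorithm that, for every admissible $f$, returns an $(\varepsilon,\delta)$-solution with probability at least $4/5$ using
$$Q=O\!\left(\frac{n^3L^3\log(nL)}{\delta}\right)$$
weak-oracle queries and $O(n^3Q)$ arithmetic operations. Failure probability $F\le1/5$ is achieved with $O(Q\log\frac1F+\delta^{-1}\log^2\frac1F)$ queries.

**Theorem 2 (lower bound).** There are absolute constants $n_0,C_0,c_0>0$ with the following property. Let $n\ge n_0$, $0<\delta\le1/2$, and
$$L_0:=\gamma^{-1}\log(B/\varepsilon)\ge C_0\log n .$$
Consider randomized algorithms that use the exact oracle and succeed with probability at least $2/3$ on every *continuous* admissible function.

1. Finding an $(\varepsilon,\delta)$-solution requires $c_0n^3L_0^3/\delta$ queries in the worst case.
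2. Finding a single point $x$ with $f(x)\le f^*+\varepsilon$ requires $c_0n^3L_0^3$ queries in the worst case.

For $\gamma=1$, in the range of Theorem 2, the query complexity of the Lee–Valiant problem therefore lies between
$$\Omega\!\left(\frac{n^3\log^3(B/\varepsilon)}{\delta}\right)
\quad\text{and}\quad
O\!\left(\frac{n^3\log^3(B/\varepsilon)}{\delta}\Big(\log n+\log\log\frac B\varepsilon\Big)\right).$$
The three exponents are simultaneously optimal. I do not know whether the remaining logarithmic factor is necessary. When also $B/\varepsilon\ge n/\gamma$, the factor $\gamma^{-3}$ is optimal in the same sense. Part 2 is nearly tight as well: sample one point from an $(\varepsilon,1/10)$-solution.

### Ideas and credit

From [LV] we take the truncated logarithm of $f$, the log-uniform smoothing scale, the principle that a nearly constant function is nearly optimal, and the observation that different rays can carry unrelated values.

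The algorithm updates a quadratic form from a few samples at a time, as in online Newton methods for convex bandits [LG, BJLR]. It estimates derivatives by the divergence theorem, as in [FKM]. The main new tool is a quadratic cut that needs only monotonicity along rays (Lemma 5). Its trace and its constant term cancel exactly in our potential function, so no sign condition on a Hessian is needed.

The lower bound has the same architecture as the bound of Rajaraman and Han [RH] for convex bandits with additive noise. They use a hidden tube, a partial trace of the posterior Fisher information, and a Sobolev inequality. Our noise is multiplicative and is built into the objective itself. This lets Hardy's inequality control a single log-determinant at all scales, which gives the sharp exponents.

## 2. Proof of Theorem 1

### 2.1 Parameters

Rescale so that $R=1$. Put $c=10^{-3}$ and
$$M=C_5L,\qquad \ell=\log(nM),\qquad a=\frac1{\min\{8n,\,C_1\ell\}},\qquad \theta=C_4(n+\ell),$$
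$$\eta=\frac{a}{C_2\,n\theta M^2},\qquad T=\Big\lceil \frac{C_3nM}{\eta}\Big\rceil,\qquad k=\lceil1/\delta\rceil,$$
$$\varepsilon'=\frac{\gamma\varepsilon}{144n^2},\qquad \tau=\frac{c\,e^{-M/c}}{nM},\qquad \Gamma=\sqrt{3nkT/c}.$$

The absolute constants $C_1,\dots,C_5\ge2$ are chosen sufficiently large, in that order. The estimates that fix the earlier constants use only $M\ge\max\{2,\log n\}$ and $\theta\ge n$, so there is no circularity. Note that $1/(8n)\le a\le1/2$.

Since $(n+\ell)\min\{n,\ell\}\le2n\ell$, we have
$$T=O(n^3L^3\log(nL)).\tag{1}$$

Let $\mathbb B$ and $\mathbb S$ be the unit ball and sphere. Write $\mathbb E_{\mathbb B}$ and $\mathbb E_{\mathbb S}$ for uniform averages over them. Define
$$h(v)=\min\{M,\ \gamma^{-1}\log\max(1,v/\varepsilon')\}\qquad(v\in\mathbb R).$$
This function is nondecreasing, takes values in $[0,M]$, and is $1/(\gamma\varepsilon')$-Lipschitz. All oracle calls request accuracy $c\gamma\varepsilon'/(30n^2)$.

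### 2.2 A sampling routine

Let $p(y)=-B+3B(|y|-1)_+$.

> **Sample$(x)$.** Draw $\log\sigma$ uniformly from $[-M/c,0]$ and $g$ uniformly from $\mathbb B$. Set $y=x+\sigma g$ and $G=\mathcal N(y,(\sigma/\Gamma)^2I)$. If $|y|>2$, return $p(y)$. Otherwise query $G$ independently $k$ times, and return the maximum of $p(y)$ and the $k$ answers.

Write the oracle's hidden points as $y+\sigma w_i$. By Markov's inequality, $\Pr(|w_i|>1)\le n/\Gamma^2$. We make at most $3kT$ queries. At a total cost of $c$ in failure probability, we may therefore analyze the process in which each $w_i$ is independently conditioned on $|w_i|\le1$. We do so from now on.

Without oracle error, the returned value would be
$$V(y,\sigma,w)=\begin{cases}\max\{p(y),\ \max_i f(y+\sigma w_i)\},&|y|\le2,\\ p(y),&|y|>2.\end{cases}$$
We call this the *exact value* of the call. The formula makes sense for all $\sigma\le2$, and
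$$0\le V-f^*\le B(2+3|y|).\tag{2}$$
All evaluation points have densities. Probabilities involving $f$ are thus well defined and may be computed with a Borel version of $f$.

Write $x^\lambda=x^*+\lambda(x-x^*)$. Note that $(x+\sigma g)^\lambda=x^\lambda+\lambda\sigma g$.

**Lemma 3.** For $\sigma\le1$, $1\le\lambda\le2$ and $b\ge f^*$,
$$V(y^\lambda,\lambda\sigma,w)-b\ge\lambda^\gamma\,(V(y,\sigma,w)-b).$$

*Proof.* It suffices to treat $b=f^*$. Replacing $p$ by $\tilde p=\max(p,f^*)$ does not change $V$. The function $\tilde p$ is convex and attains its minimum $f^*$ at $x^*$. Hence each of
$$\lambda^{-\gamma}(\tilde p(y^\lambda)-f^*),\qquad \lambda^{-\gamma}\big(f((y+\sigma w_i)^\lambda)-f^*\big)$$
is nondecreasing in $\lambda$.

The set of $\lambda\in[1,2]$ with $|y^\lambda|\le2$ is an initial interval, possibly empty. On it, $\lambda^{-\gamma}(V-f^*)$ is the maximum of these functions. After it, $\lambda^{-\gamma}(V-f^*)$ is the first function. The two expressions agree when $|y^\lambda|=2$, because then $p=2B$ and the values of $f$ are at most $B$. ∎

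The next lemma turns the single point $x^*$ into a ball of approximate star centers. This will prevent our ellipsoids from becoming arbitrarily thin.

**Lemma 4.** Fix $b\ge f^*$. For the exact value $V$ of Sample$(x)$, put
$$\bar h(x)=\mathbb E\,h(V-b),\qquad q(x)=\Pr\big(0<h(V-b)<M\big).$$
Then $\bar h$ is Lipschitz. If $|x'-x^*|\le\tau$, then
$$(x-x')\cdot\nabla\bar h(x)\ge q(x)-2c\qquad\text{for almost every }x.$$

*Proof.* Given $\sigma$ and $w$, translating $x$ by $v$ changes the law of $x+\sigma g$ by at most $n|v|/\sigma$ in total variation. So $\bar h$ has Lipschitz constant at most $nMe^{M/c}=c/\tau$.

Write $H(x,\sigma)=h(V(x+\sigma g,\sigma,w)-b)$. For $\lambda=e^s$ with $s>0$ small, Lemma 3 gives
$$H(x^\lambda,\lambda\sigma)\ge H(x,\sigma)+s\,\mathbf 1\{0<H(x,\sigma)\le M-s\}.$$
The laws of $\sigma$ and $\lambda\sigma$ are at total variation distance $cs/M$. Since $0\le H\le M$,
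$$\bar h(x^\lambda)\ge\bar h(x)+s\Pr(0<H(x,\sigma)\le M-s)-cs.$$
Letting $s\downarrow0$ gives $(x-x^*)\cdot\nabla\bar h(x)\ge q(x)-c$ wherever $\bar h$ is differentiable. Replacing $x^*$ by $x'$ costs at most $c$. ∎

### 2.3 A quadratic cut

For $z\in\mathbb B$, define two quadratic polynomials in $u\in\mathbb R^n$:
$$\alpha_z(u)=(1+a\,u\cdot z)(1-u\cdot z),\qquad
\beta_z(u)=1+a\Big(1+\frac1n\Big)u\cdot z-\frac an|u|^2 .$$

Suppose $|u|^2\le2n/a$. Then $|u|\le4n$ and $a|u|\le\sqrt n$. For $z$ uniform on $\mathbb B$ or $\mathbb S$, we have $\mathbb E(u\cdot z)^2\le2/a$ and $\mathbb E(u\cdot z)^4\le12/a^2$. It follows that
$$|\alpha_z(u)|,\ |\beta_z(u)|\le7n,\qquad
\mathbb E_{\mathbb S}\alpha_z(u)^2+\mathbb E_{\mathbb B}\beta_z(u)^2=O(1/a),\tag{3}$$
with a numerical implied constant.

**Lemma 5.** Let $|u|^2\le2n/a$. Let $\mathsf h:\mathbb B\to[0,M]$ be Lipschitz, and suppose that $(z-u)\cdot\nabla\mathsf h(z)\ge q(z)-2c$ almost everywhere, where $q\ge0$. Then
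$$\mathbb E_{\mathbb S}[\mathsf h(z)\alpha_z(u)]-\mathbb E_{\mathbb B}[\mathsf h(z)\beta_z(u)]\ \ge\ \frac{\frac12\mathbb E_{\mathbb B}q-5c}{n}.$$

*Proof.* For Lipschitz $\phi$, the divergence theorem applied to $(z-u)\phi\,\mathsf h$ gives
$$\mathcal I(\phi):=\frac1n\mathbb E_{\mathbb B}[\phi\,(z-u)\cdot\nabla\mathsf h]
=\mathbb E_{\mathbb S}[\mathsf h\,\phi\,(1-u\cdot z)]-\mathbb E_{\mathbb B}\Big[\mathsf h\Big(\phi+\frac{(z-u)\cdot\nabla\phi}{n}\Big)\Big].\tag{4}$$
The left side of the lemma is $\mathcal I(\phi)$ for $\phi=1+a\,u\cdot z$. Write $\phi=\phi_1-\psi$, where $\phi_1=\max(\phi,1/2)$ and $\psi=(1/2-\phi)_+$.

We have $\phi_1\ge1/2$ and $\mathbb E_{\mathbb B}\phi_1\le1+\sqrt{2a}\le2$. The hypothesis therefore gives
$$n\,\mathcal I(\phi_1)\ge\tfrac12\mathbb E_{\mathbb B}q-4c .$$

It remains to show $|\mathcal I(\psi)|\le c/n$. If $a=1/(8n)$, then $a|u|\le1/2$, so $\psi=0$ on $\mathbb B$.

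Otherwise $a=1/(C_1\ell)$. We use the spherical cap bound $\Pr(z\cdot e\ge t)\le e^{-nt^2/2}$, for a unit vector $e$ and $t\ge0$ [B, Lemma 2.2]. It holds on $\mathbb S$, and hence on $\mathbb B$. Under either measure, the set $\{\psi>0\}$ thus has probability at most $e^{-1/(16a)}$.

On that set, $\psi,|\nabla\psi|\le n$ and $|1-u\cdot z|,|z-u|\le5n$. The right side of (4) now gives
$$|\mathcal I(\psi)|\le8n^2M\,(nM)^{-C_1/16}\le c/n$$
for large $C_1$. ∎

### 2.4 The algorithm

The state is a quadratic polynomial
$$P_t(x)=(x-\mu_t)^{\mathsf T}\Lambda_t(x-\mu_t)-d_t,\qquad P_0(x)=|x|^2/4-1 .$$

> For $t=0,\dots,T-1$:
>
> 1. Compute $A$ with $A^{\mathsf T}\Lambda_tA=(a/n)I$.
> 2. Independently draw $z_0,z_1$ uniformly from $\mathbb B$, and $z_2$ uniformly from $\mathbb S$. Let $Y_i=\text{Sample}(\mu_t+Az_i)$. Let $G_t$ be the Gaussian defined in the call with $i=0$.
> 3. Set $H_i=h(Y_i-Y_0)$ for $i=1,2$, and $m_t=\min(H_1,1)$.
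> 4. With $u=A^{-1}(x-\mu_t)$, define
> $$X_t(x)=H_1\beta_{z_1}(u)-H_2\alpha_{z_2}(u)+\frac{m_t/2-8c+c|x|^2/4}{n}.$$
> 5. Set $P^+=P_t+\eta X_t$ and $P_{t+1}=P^+/\max\{1,-\min P^+\}$.
>
> Return $G_t$ for a uniformly random $t\in\{0,\dots,T-1\}$.

The algorithm makes at most $3kT$ queries and uses $O(n^3+k)$ operations per round. By (1), these costs are as claimed.

We show that a potential grows with $\sum_t m_t$, that the potential stays bounded, and that a small mean of $m_t$ certifies the output.

### 2.5 Progress

Define $\Phi_t=\frac1n\log\det\Lambda_t+\min P_t$.

**Lemma 6.** On every run, $d_t\le1$, $\Lambda_t\succeq\frac{c\eta}{8n}I$, and
$$\Phi_{t+1}-\Phi_t\ge\frac\eta n\Big(\frac{m_t}2-9c\Big).$$

*Proof.* The first two claims hold at $t=0$. For the inductive step, first omit the term $c|x|^2/(4n)$ from $X_t$. In the coordinate $u$, the polynomial $P^+$ is then
$$\frac an\,u^{\mathsf T}Nu+\eta\,v\cdot u-d_t+\eta(H_1-H_2)+\frac\eta n\Big(\frac{m_t}2-8c\Big),$$
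where
$$N=I+\eta\,(nH_2z_2z_2^{\mathsf T}-H_1I),\qquad v=(1-a)H_2z_2+a(1+1/n)H_1z_1 .$$

We have $N\succeq I/2$ and $|v|\le2M$. Consequently
$$\min P^+\ge-d_t+\eta(H_1-H_2)+\frac\eta n\Big(\frac{m_t}2-8c\Big)-\frac{2n\eta^2M^2}{a}.\tag{5}$$
Since $|z_2|=1$ and $\log(1+s)\ge s-s^2$ for $s\ge-1/2$,
$$\frac1n\log\det N\ge\eta(H_2-H_1)-2n\eta^2M^2.\tag{6}$$

The left side of (6) is the change in $\frac1n\log\det\Lambda$. When we add (5) and (6), the terms $\pm\eta(H_1-H_2)$ cancel. The second-order terms total at most $4n\eta^2M^2/a\le c\eta/n$, provided $C_2\ge4/c$. This gives the claimed increase before rescaling.

Restoring the omitted term can only increase the determinant and the minimum. It also makes the quadratic part of $P^+$ at least $\frac{c\eta}{4n}I$.

Finally, (5) shows that the divisor $D$ in Step 5 lies in $[1,2]$. Dividing by $D$ changes the potential by $D-1-\log D\ge0$, and gives both claimed bounds on the new state. ∎

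### 2.6 The approximate centers stay in the ellipsoid

Let $x_0=x^*$ and $x_j=x^*+\tau e_j$ for $1\le j\le n$. Call a state *valid* if $P_t(x_j)\le1$ for all $0\le j\le n$. In a valid state,
$$(x_j-\mu_t)^{\mathsf T}\Lambda_t(x_j-\mu_t)\le2.\tag{7}$$
Equivalently, $u_j=A^{-1}(x_j-\mu_t)$ satisfies $|u_j|^2\le2n/a$.

Write $\mathbb E_t$ and $\Pr_t$ for conditioning on the history before round $t$. Let $V_0,V_1,V_2$ be the exact values of the three calls in that round. The requested oracle accuracy ensures
$$|H_i-h(V_i-V_0)|\le c/(15n^2).\tag{8}$$

**Lemma 7.** In a valid state, $h(V_1-V_0)<M$.

*Proof.* Lemma 6 gives $\|A\|^2\le4/(c\eta)$. The point $y$ in the call with $i=1$ satisfies
$$|y|\le2+|A(z_1-u_0)|\le2+5n\|A\| .$$
By (2) and $V_0\ge f^*$,
$$\frac{V_1-V_0}{\varepsilon'}\le C'(nM)^5\frac{B}{\gamma\varepsilon},$$
where $C'\ge1$ does not depend on $C_5$.

Each of $1$, $\log n$ and $\log\frac B{\gamma\varepsilon}$ is at most $\gamma L$, and $\log L\le2\gamma L$. So $\gamma^{-1}$ times the logarithm of the right side is at most $(\log C'+5\log C_5+16)L$. This is less than $M=C_5L$ for large $C_5$. ∎

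**Lemma 8.** With probability at least $1-c$, all of $P_0,\dots,P_T$ are valid. Moreover,
$$\frac1T\sum_{t<T}\mathbb E\,m_t\le21c .$$

*Proof.* Fix a valid state and an index $j$. Suppose first that this round has no oracle error.

Condition on $V_0=b$. Apply Lemma 4 with $x'=x_j$, and then Lemma 5 to $\mathsf h(z)=\bar h(\mu_t+Az)$ and $u=u_j$. By Lemma 7, $m_t\le\mathbf 1\{0<H_1<M\}$. So the term $\frac12\mathbb E_{\mathbb B}q$ in Lemma 5 is at least the conditional mean of $m_t/2$. As $|x_j|\le2$, the mean of $X_t(x_j)$ is at most $(5c-8c+c)/n$.

By (3) and (8), oracle error changes $X_t(x_j)$ by at most $c/n$. Using (3) again, the actual update satisfies
$$\mathbb E_tX_t(x_j)\le-\frac cn,\qquad |X_t(x_j)|\le15nM,\qquad \mathbb E_tX_t(x_j)^2\le\frac{CM^2}{a},$$
for a numerical constant $C$.

For large $C_2$ we have $\theta\eta|X_t(x_j)|\le1$. The inequality $e^s\le1+s+s^2$ for $|s|\le1$ then gives
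$$\mathbb E_t\,e^{\theta\eta X_t(x_j)}\le1-\frac{\theta\eta}n\Big(c-\frac C{C_2}\Big)\le1 .$$
For $D\ge1$ and real $s$, we have $e^{s/D}\le1+e^s$. Hence, in a valid state,
$$\mathbb E_t\,e^{\theta P_{t+1}(x_j)}\le1+e^{\theta P_t(x_j)}.$$

Stop at the first invalid state, or at time $T$ if there is none. Since $P_0(x_j)\le0$, the stopped exponential has mean at most $T+1$. By Markov's inequality and a union bound over $j$, an invalid state occurs with probability at most $(n+1)(T+1)e^{-\theta}$. This is at most $c$ for large $C_4$, because
$$T\le1+8C_2C_3n^3\theta M^3,\qquad e^{-\theta}\le\frac2\theta\,(nM)^{-C_4/2}.$$

Now suppose $P_T$ is valid. By (7) and the triangle inequality, $\tau^2(\Lambda_T)_{jj}\le8$ for every $j\ge1$. Hadamard's inequality and $\min P_T\le1$ give
$$\Phi_T-\Phi_0\le\log(32/\tau^2)+2=O(M),$$
with a numerical implied constant. Summing Lemma 6 gives, for large $C_3$,
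$$\frac1T\sum_{t<T}m_t\le18c+\frac{2n(\Phi_T-\Phi_0)}{\eta T}\le20c .$$
The remaining runs contribute at most $c$ to the expectation. ∎

### 2.7 The output

**Lemma 9.** In a valid state,
$$\Pr\nolimits_t\big(G_t\text{ is not an }(\varepsilon,\delta)\text{-solution}\big)\le8(\mathbb E_tm_t+c).$$

*Proof.* All probabilities here are conditional on the history. The variables $Z_i=V_i-f^*$, for $i=0,1$, are independent and identically distributed.

Put $s=1/(12n^2)$ and $\lambda=1+s$. Dilation about $x^*$ sends $(z_0,\sigma)$ to $(u_0+\lambda(z_0-u_0),\lambda\sigma)$. Both $\mathbb B$ and its image contain the centered ball of radius $1-s|u_0|$. So the law of the pair changes in total variation by at most
$$ns(1+|u_0|)+cs/M\le1/2 .$$
By Lemma 3, the dilation multiplies $Z_0$ by at least $\lambda^\gamma$. Therefore
$$\Pr(\lambda^{-\gamma}r<Z_0\le r)\le1/2\qquad(r>0).\tag{9}$$

We have $\lambda^{-\gamma}\le1-\gamma s/2$. For $v>\varepsilon$, the interval in (9) with $r=v+3\varepsilon'$ thus contains $[v-3\varepsilon',v+3\varepsilon']$. By symmetry and independence,
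$$\Pr(Z_1-Z_0>3\varepsilon')=\tfrac12\Pr(|Z_1-Z_0|>3\varepsilon')\ge\tfrac14\Pr(Z_0>\varepsilon).$$
Since $h(3\varepsilon')\ge1$, inequality (8) yields $\Pr(Z_0>\varepsilon)\le4(\mathbb E_tm_t+c)$.

Now condition on a value of $G_t$ that is not a solution. If its mean $y$ has $|y|>2$, then $Z_0>B\ge\varepsilon$. Otherwise the $k$ hidden points are within total variation $c$ of independent draws from $G_t$. In that case $Z_0>\varepsilon$ with probability at least $1-(1-\delta)^k-c>1/2$. The lemma follows. ∎

Average Lemma 9 over $t$ and apply Lemma 8. Including the conditioning in Section 2.2, the failure probability is at most
$$c+c+8(21c+c)=178c<1/5 .$$

To reach failure probability $F$, run $O(\log\frac1F)$ independent copies with parameters $(\varepsilon/2,\delta/4)$. Query each output $N$ times to accuracy $\varepsilon/4$, where $N$ is a sufficiently large multiple of $\delta^{-1}\log\frac1F$. Score each output by its $(\lfloor\delta N/2\rfloor+1)$-st largest answer.

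By Chernoff bounds, with probability at least $1-F$ some output has score at most $f^*+3\varepsilon/4$, while every output that is not an $(\varepsilon,\delta)$-solution has a larger score. Return the output of least score. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

Notation in this section is independent of Section 2. We take $n_0$ and $C_0$ sufficiently large, and rescale so that $R=2n$.

### 3.1 The instances

Put
$$d=\lfloor n/2\rfloor,\qquad k=n-d,\qquad \Delta=L_0/3,\qquad\kappa=e^{-\Delta}.$$
Let $\Theta=(W,\theta)\in\mathbb R^{k\times d}\times\mathbb R^d$ have independent standard Gaussian entries. For $x=(u,v)\in\mathbb R^d\times\mathbb R^k$, define
$$\varphi(x)=\max\Big\{|v-Wu|,\ \ \kappa\Big(1-\frac{2\,\theta\cdot u}{\sqrt d}\Big),\ \ \kappa(|u|-1)\Big\},
\qquad x^*=\frac{(\theta,W\theta)}{|\theta|}.$$
The function $\varphi$ is convex and nonnegative.

With probability at least $0.99$, we have $\sqrt d/2\le|\theta|\le2\sqrt d$ and $\|W\|_F\le n$. On this event, $\varphi(x^*)=0$, $|x^*|\le R$, and $\varphi\le n^4$ on the ball of radius $10nR$. For any continuous $\xi:\mathbb S^{n-1}\to[0,1]$, the function
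$$f(x)=B\left(\xi\Big(\frac{x-x^*}{|x-x^*|}\Big)\frac{\varphi(x)}{n^4}\right)^{\gamma},\qquad f(x^*)=0,\tag{10}$$
is then continuous and admissible, with $f^*=0$.

We will make the values of $\xi$ look like independent draws from the following law $\nu$. With probability $1-2\delta$, set $\xi=0$. Otherwise let $\log\xi$ have density
$$\rho(s)=\frac2\Delta\sin^2\Big(\frac{\pi s}\Delta\Big)\mathbf 1_{[-\Delta,0]}(s).$$
Since $e^\Delta\ge2n^4$, every draw from $\nu$ satisfies
$$\xi\ne0\ \text{ and }\ \varphi(x)>\kappa/2\quad\Longrightarrow\quad B\big(\xi\varphi(x)/n^4\big)^\gamma>\varepsilon.\tag{11}$$

In the *noisy model*, the query $x_t$ returns $Y_t=\xi_t\varphi(x_t)$, with a fresh independent $\xi_t\sim\nu$.

**Proposition 10.** Suppose an algorithm in the noisy model makes $T$ queries and outputs $\hat x$ with $\Pr(\varphi(\hat x)\le\kappa/2)\ge1/5$, where the probability includes the draw of $\Theta$. Then $T=\Omega(n^3\Delta^3/\delta)$.

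### 3.2 Proof of Proposition 10

Let $\mathbb E_t$ denote conditioning on the algorithm's random seed and its first $t$ answers. For each fixed $x$, we have $\varphi(x)>0$ for almost every $\Theta$. By induction and Bayes' rule, the posterior of $\Theta$ has density
$$\pi_t(\Theta)\ \propto\ e^{-|\Theta|^2/2}\prod_{i\le t:\,Y_i\ne0}\rho\big(\log Y_i-\log\varphi_\Theta(x_i)\big).$$

For fixed $Y>0$, the function $r\mapsto\sqrt{\rho(\log Y-\log r)}$ is Lipschitz and compactly supported in $(0,\infty)$. Also $\varphi_\Theta(x)$ is Lipschitz in $\Theta$. Thus $\sqrt{\pi_t}$ is a Gaussian function times a bounded Lipschitz function. This justifies the integrations by parts below and makes the following matrices finite.

Define the scores
$$S_t=\nabla_W\log\pi_t\in\mathbb R^{k\times d},\qquad s_t=\nabla_\theta\log\pi_t+\theta\in\mathbb R^d .$$
With $\omega=d/(4\kappa^2)$, define the $d\times d$ matrices
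$$J_t=\mathbb E_t[S_t^{\mathsf T}S_t],\qquad K_t=\mathbb E_t[s_ts_t^{\mathsf T}],\qquad N_t=J_t+\omega K_t .$$
Initially $J_0=kI$ and $K_0=0$.

For a unit vector $w$, integration by parts gives $\mathbb E_t[(Ww)\cdot(S_tw)]=-k$. By Cauchy–Schwarz,
$$N_t\succeq J_t\succeq Z_t^{-1}I,\qquad\text{where } Z_t=1+\frac{\mathbb E_t\|W\|_F^2}{k^2}\ \text{ and }\ \mathbb EZ_t\le2.\tag{12}$$

**Step 1: the effect of one query.** Let the next query be $x=(u,v)$, and write $\varphi=\varphi(x)$. At the true parameter,
$$S_{t+1}=S_t+\zeta\,\frac{\nabla_W\varphi}{\varphi},\qquad s_{t+1}=s_t+\zeta\,\frac{\nabla_\theta\varphi}{\varphi}.$$
Here $\zeta=0$ if $\xi_{t+1}=0$, and $\zeta=-(\rho'/\rho)(\log\xi_{t+1})$ otherwise. The variable $\zeta$ is independent of $\Theta$ and the past. It has mean zero and variance
$$\mathcal J=2\delta\int\frac{(\rho')^2}{\rho}=\frac{8\pi^2\delta}{\Delta^2}.$$

Almost everywhere, the gradient of $\varphi$ in $\Theta$ equals the gradient of one of the three terms defining it. In each case, the choice of $\omega$ gives
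$$(\nabla_W\varphi)^{\mathsf T}\nabla_W\varphi+\omega\,\nabla_\theta\varphi\,(\nabla_\theta\varphi)^{\mathsf T}\preceq uu^{\mathsf T}.$$

If $u=0$, the posterior does not change. Otherwise $\mathbb E_t|v-Wu|^{-2}$ is finite by Step 2 below. The cross terms involving $\zeta$ are then integrable and have mean zero. Since $\varphi\ge|v-Wu|$,
$$\mathbb E_tN_{t+1}\preceq N_t+\mathcal J\,\mathbb E_t\big[|v-Wu|^{-2}\big]\,uu^{\mathsf T}.\tag{13}$$

**Step 2: Hardy's inequality.** For $k\ge3$, $g\in H^1(\mathbb R^k)$ and $v\in\mathbb R^k$, the classical Hardy inequality states
$$\int\frac{g(y)^2}{|y-v|^2}\,dy\le\frac4{(k-2)^2}\int|\nabla g(y)|^2\,dy .$$

Take $w=N_t^{-1}u/(u^{\mathsf T}N_t^{-1}u)$, so that $w\cdot u=1$. Make the linear change of variables
$$W=W'+yw^{\mathsf T},\qquad y=Wu,\qquad W'u=0 .$$
Then $\nabla_y\sqrt{\pi_t}=\frac12\sqrt{\pi_t}\,S_tw$. Apply Hardy's inequality to $\sqrt{\pi_t}$ in the variable $y$, and integrate over $W'$ and $\theta$. This gives
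$$\mathbb E_t\big[|v-Wu|^{-2}\big]\le\frac{w^{\mathsf T}J_tw}{(k-2)^2}\le\frac1{(k-2)^2\;u^{\mathsf T}N_t^{-1}u}.\tag{14}$$

By (13) and (14),
$$\mathbb E_t\operatorname{tr}(N_t^{-1}N_{t+1})\le d+\frac{\mathcal J}{(k-2)^2}.$$
Concavity of $\log\det$ gives $\log\det N_{t+1}\le\log\det N_t+\operatorname{tr}(N_t^{-1}N_{t+1})-d$. Together with (12), this shows inductively that the log-determinants are integrable, and that
$$\mathbb E\log\det N_T\le d\log k+\frac{T\mathcal J}{(k-2)^2}.\tag{15}$$

**Step 3: success requires information in many directions.** Let $D$ be the number of eigenvalues of $K_T$ larger than $10^{-6}$. Write $\hat x=(\hat u,\hat v)$, and let $e=\hat u/|\hat u|$. If $\hat u=0$, take any unit vector $e$.

On the event $\varphi(\hat x)\le\kappa/2$, we have $\theta\cdot\hat u\ge\sqrt d/4$ and $|\hat u|\le3/2$. Hence
$$\mathbb E(\theta\cdot e)^2\ge d/180 .$$

Fix the seed and the answers. There are at least $d-1-D$ orthonormal vectors $b$ that are orthogonal to $e$ and satisfy $b^{\mathsf T}K_Tb\le10^{-6}$. For each of them, integration by parts and Cauchy–Schwarz give
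$$\mathbb E_T(\theta\cdot b)^2=1+\mathbb E_T[(\theta\cdot b)(s_T\cdot b)]\ge1-10^{-3}\sqrt{\mathbb E_T(\theta\cdot b)^2}.$$
So $\mathbb E_T(\theta\cdot b)^2\ge0.999$. Summing over these vectors and $e$, and taking expectations,
$$d=\mathbb E|\theta|^2\ge\frac d{180}+0.999\,(d-1-\mathbb ED).$$
For large $d$, it follows that $\mathbb ED\ge d/400$.

**Step 4: comparison.** At least $D$ eigenvalues of $N_T$ are at least $10^{-6}\omega\ge e^\Delta$. By (12), all the others are at least $1/Z_T$. Jensen's inequality gives
$$\mathbb E\log\det N_T\ge\Delta\,\mathbb ED-d\log2 .$$
Combining this with (15), and using $\Delta\ge(C_0/3)\log n$,
$$\frac{T\mathcal J}{(k-2)^2}\ge\frac{d\Delta}{400}-d\log(2k)\ge\frac{d\Delta}{800}.$$
Therefore
$$T\ge\frac{d\,(k-2)^2\Delta^3}{6400\pi^2\,\delta}.\qquad∎$$

### 3.3 From the noisy model to fixed continuous functions

Fix an exact-oracle algorithm for part 1 with worst-case query bound $T$. We may assume that it always makes exactly $T$ distinct queries and returns a Gaussian $G$, whatever answers it receives.

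Extend its run by querying $N$ independent points from $G$. Choose $N$ so large that an average of $N$ independent, identically distributed Bernoulli variables is at distance less than $\delta/10$ from its mean with probability at least $0.99$.

**Coupling.** Run the extended algorithm in the noisy model, giving it the answers $B(Y_t/n^4)^\gamma$. Its $T+N$ query points are almost surely distinct.

Given the seed and all answers, $\Theta$ has a density. Hence so does the last block $W\theta/|\theta|\in\mathbb R^k$ of $x^*$. Since $k\ge2$, almost surely $x^*$ lies on no line through two query points. The directions from $x^*$ to the query points are therefore almost surely distinct.

Choose a finite Borel partition of $\mathbb S^{n-1}$ so fine that these directions lie in different cells with probability at least $0.995$. By inner regularity, the cells have compact subsets $E_j$ whose union contains all the directions with probability at least $0.995$. These sets are deterministic: they depend on the algorithm, but not on $\Theta$ or the seed.

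Choose continuous functions $\chi_j:\mathbb S^{n-1}\to[0,1]$ with disjoint supports and $\chi_j=1$ on $E_j$. In (10), take
$$\xi=\sum_j\xi^{(j)}\chi_j,\qquad\xi^{(j)}\sim\nu\ \text{ independently}.$$
Reveal $\xi^{(j)}$ only when a query direction first falls in $E_j$. The exact run on this random function can then be coupled to agree with the noisy run until a direction misses every $E_j$ or revisits one. So the two runs agree throughout with probability at least $0.99$.

**Part 1.** Let $\mathcal E$ be the event that at most $1.1\delta N$ of the last $N$ answers exceed $\varepsilon$. In the exact run,
$$\Pr(\mathcal E)\ge0.99\cdot\tfrac23\cdot0.99>0.65 .$$
Hence $\Pr(\mathcal E)>0.64$ in the noisy run.

In the noisy run, condition on $\Theta$ and $G$. Suppose $G\{\varphi>\kappa/2\}\ge0.6$. By (11), each of the last $N$ answers then exceeds $\varepsilon$ independently with probability at least $1.2\delta$. In that case $\mathcal E$ has conditional probability at most $0.01$.

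It follows that $G\{\varphi\le\kappa/2\}>0.4$ with probability at least $0.63$. Drawing $\hat x$ from $G$ gives a $T$-query algorithm in the noisy model with
$$\Pr(\varphi(\hat x)\le\kappa/2)\ge0.4\cdot0.63>1/5 .$$
Proposition 10 gives $T=\Omega(n^3L_0^3/\delta)$.

**Part 2.** Use the law $\nu$ with $\delta=1/2$, so that its draws are never zero. With one extra query, we may assume that the output point $\hat x$ has been queried. The same coupling shows that, in the noisy run, the answer at $\hat x$ is at most $\varepsilon$ with probability at least $0.99\cdot\frac23-0.01$. By (11), this implies $\varphi(\hat x)\le\kappa/2$. Proposition 10 gives $T+1=\Omega(n^3L_0^3)$. This proves Theorem 2. ∎
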